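\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Sd}{\mathbb{S}^{d-1}}
\newcommand{\Hm}{\mathcal{H}^{d-1}}
\newcommand{\dH}{\,\mathrm{d}\mathcal{H}^{d-1}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\dV}{\,\mathrm{d}V_t}
\newcommand{\dmu}{\,\mathrm{d}\mu}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title[Global weak solutions of surface diffusion flow]{Global weak solutions of surface diffusion flow: Existence and weak-strong uniqueness based on relative entropies}
\author{Claude}
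\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global-in-time weak solutions of surface diffusion flow in every dimension, starting from any set of finite volume and finite perimeter. We prove that every weak solution coincides with the classical one as long as the latter exists and stays embedded. The solution concept is dictated by a relative entropy argument in which the velocity is written as the divergence of a skew-symmetric matrix field. In the plane, our solutions satisfy the distributional equation on the reduced boundary unconditionally. In higher dimensions they do so up to a flux through hidden boundaries, which can be made as small as desired.
\end{abstract}

\maketitle

\section{Introduction}

The surface diffusion flow
\begin{align}\label{SD}
v=\Delta_\Gamma H\qquad\text{on }\Gamma(t)=\partial\Omega(t)\subset\Rd
\end{align}
was introduced by Mullins \cite{Mullins} to describe solids which change their shape by the migration of atoms along their surface. Here $v$ is the outer normal velocity and $H$ is the mean curvature, taken positive on spheres. Classical solutions exist for a short time \cite{EG,EMS}, and for all times near spheres and other stable equilibria \cite{EG,EMS,AFJM}. In general, however, the surface may run into itself \cite{GigaIto,MayerSimonett}, so that weak solutions are needed.

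As \eqref{SD} has no comparison principle, viscosity solutions are not available. Cahn and Taylor \cite{CahnTaylor} proposed a variational time discretization, which has been shown to converge in three dimensions for regular data and as long as the flow is smooth \cite{CFJK}. The work closest to ours is that of Kroemer and Laux \cite{KL}, who point out that no theory of weak solutions has been developed. They introduce a class of $BV$ solutions, without an existence result, and prove weak-strong uniqueness if $d=2$ or if the strong solution is stationary. To our knowledge, global existence for general data has remained open in all dimensions, and weak-strong uniqueness has remained open for $d\geq3$.

The flow \eqref{SD} preserves the volume and dissipates the perimeter $P$,
\begin{align*}
\frac{d}{dt}P(\Omega(t))=-\int_{\Gamma(t)}|\nabla_\Gamma H|^2\dH .
\end{align*}
This gives no bound on $H$ itself, as any union of small disjoint balls is stationary. Our starting point is that $H$ can be eliminated. Let $n$ be the inner unit normal and $\Pi_n:=\mathrm{Id}-n\otimes n$. For a smooth compactly supported skew-symmetric matrix field $A$, the vector field $(\Div A)_k:=\sum_i\partial_iA_{ki}$ is divergence-free, and the divergence theorem gives
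\begin{align}\label{Motivation}
\int_\Gamma\Pi_n:\nabla\Div A\dH=-\int_\Gamma H\,n\cdot\Div A\dH=-\int_\Gamma\nabla_\Gamma H\cdot An\dH .
\end{align}
Since $An$ ranges over all tangential fields, this identity determines $\nabla_\Gamma H$. It is stable under weak convergence, and it is all that the relative entropy method of Fischer, Laux, and Simon \cite{FLS} needs to know about the curvature.

\begin{definition}\label{DefWeak}
Let $\Omega_0\subset\Rd$ have finite volume and finite perimeter. A weak solution of \eqref{SD} with initial datum $\Omega_0$ consists of
\begin{itemize}
\item sets $\Omega(t)$, $t\geq0$, of finite volume, with indicator functions $\chi(\cdot,t)$ and $\Omega(0)=\Omega_0$,
\item a measurable family of Radon measures $V_t$ on $\Rd\times\Sd$,
\item a vector field $G\in L^2(V_t\dt;\Rd)$ with $G(x,n,t)\cdot n=0$,
\item a function $e:[0,\infty)\to[0,\infty)$ with $e(0)=P(\Omega_0)$,
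\end{itemize}
subject to the following conditions. For a.\,e.\ $t$, all $X\in C^1_c(\Rd;\Rd)$, and all skew-symmetric $A\in C_c^\infty(\Rd;\R^{d\times d})$,
\begin{subequations}
\begin{gather}
\label{Compat}
\int X\cdot n\dV=-\int\chi\Div X\dx,\qquad V_t(\Rd\times\Sd)\leq e(t),\\
\label{Curvature}
\int\Pi_n:\nabla\Div A\dV=-\int G\cdot An\dV .
\end{gather}
For all $0\leq t_1<t_2$ and all $\varphi\in C^1_c(\Rd)$,
\begin{gather}
\label{Continuity}
\int\big(\chi(\cdot,t_2)-\chi(\cdot,t_1)\big)\varphi\dx=-\int_{t_1}^{t_2}\!\!\int G\cdot\nabla\varphi\dV\dt,\\
\label{Dissipation}
e(t_2)+\int_{t_1}^{t_2}\!\!\int|G|^2\dV\dt\leq e(t_1).
\end{gather}
\end{subequations}
\end{definition}

By \eqref{Motivation}, a smooth family of embedded surfaces, taken with multiplicity one and with $e=P(\Omega(\cdot))$, is a weak solution if and only if $G=\nabla_\Gamma H$ and \eqref{SD} holds.

We record some consequences of the definition. By \eqref{Compat}, \eqref{Continuity}, and lower semicontinuity, $P(\Omega(t))\leq e(t)$ for every $t$. By a cutoff argument, \eqref{Continuity} extends to bounded $\varphi$ with bounded gradient, so the volume is conserved. Mollifying $\chi$ at the scale $|t_2-t_1|^{1/4}$ then gives $|\Omega(t_1)\triangle\Omega(t_2)|\leq CP(\Omega_0)|t_2-t_1|^{1/4}$. Time-dependent test functions are admissible in \eqref{Continuity}, with the additional term $\iint\chi\,\partial_t\varphi\dx\dt$ on the right.

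We call a reduced boundary $\Gamma$ \emph{$C^2$-rectifiable} if countably many $C^2$ hypersurfaces cover $\Hm$-almost all of it. Their mean curvature vectors agree a.\,e.\ on overlaps, so they define a mean curvature vector $Hn$ on $\Gamma$ which depends on $\Gamma$ only. We write $\nabla_\Gamma H$ for the approximate tangential gradient of $H$.

\begin{theorem}\label{ThmExistence}
Let $d\geq2$, let $\Omega_0\subset\Rd$ have finite volume and finite perimeter, and let $\delta>0$. There is a weak solution with initial datum $\Omega_0$ which has the following properties.
\begin{enumerate}
\item[(i)] For all $t\geq0$ we have $0\leq e(t)-P(\Omega(t))\leq\delta$.
\item[(ii)] For a.\,e.\ $t$, the reduced boundary $\Gamma(t)=\partial^*\Omega(t)$ is $C^2$-rectifiable, its mean curvature $H$ is approximately differentiable a.\,e., and
\begin{align*}
\int_{\Gamma(t)}|\nabla_\Gamma H|^2\dH\leq|e'(t)|.
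\end{align*}
\item[(iii)] In the sense of distributions,
\begin{align}\label{BVform}
\partial_t\chi=\Div\big(\nabla_\Gamma H\,\Hm\llcorner\Gamma(t)+R_t\big).
\end{align}
If $d=2$, then $R_t=0$. If $d\geq3$, then $R_t$ is a vector measure with
\begin{align}\label{Residual}
|R_t|(\Rd)^2\leq9\,|e'(t)|\big(e(t)-P(\Omega(t))\big)\qquad\text{for a.\,e.\ }t.
\end{align}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{ThmUniqueness}
Let $d\geq2$ and let $I(t)=\partial\Omega_I(t)$, $t\in[0,T]$, be a smooth family of embedded hypersurfaces solving \eqref{SD}, where $\Omega_I(t)$ is bounded and has the indicator function $\chi_I(\cdot,t)$. For any weak solution, let $E$ be the relative entropy \eqref{DefE} and set
\begin{align*}
E_{\mathrm{vol}}(t):=\int|\chi-\chi_I|\min\{\dist(x,I(t)),1\}\dx .
\end{align*}
Then
\begin{align}\label{Stability}
\sup_{t\in[0,T]}\big(E(t)+E_{\mathrm{vol}}(t)\big)\leq C\big(d,T,(I(t))_{t\in[0,T]}\big)\big(E(0)+E_{\mathrm{vol}}(0)\big).
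\end{align}
If $\Omega_0=\Omega_I(0)$, then $\Omega(t)=\Omega_I(t)$ up to null sets and $e(t)=P(\Omega_I(t))$ for all $t\in[0,T]$. Moreover, for a.\,e.\ $t\in[0,T]$ the measure $V_t$ is the multiplicity-one oriented varifold of $I(t)$ and $G=\nabla_IH$.
\end{theorem}

\begin{remark}
The measure $R_t$ accounts for the flux through hidden boundaries, namely sheets of higher multiplicity and parts of unbounded curvature. By (i) and \eqref{Residual}, $\int_0^\infty|R_t|(\Rd)^2\dt\leq9\delta P(\Omega_0)$. For $d\geq3$ we do not prove that $R_t$ vanishes after the first singularity. The conditions of Definition~\ref{DefWeak} hold exactly in every dimension. Theorem~\ref{ThmUniqueness} refers to these conditions and not to \eqref{BVform} alone, and we claim no uniqueness beyond singularities.
\end{remark}

The relative entropy and the weighted volume error are those of \cite{FLS,FHLS}; see also \cite{JerrardSmets}. Solenoidal extensions of the velocity were used for volume-preserving flows in \cite{Laux,KL}. The proof in \cite{KL} compares $H^{-1}$ potentials on two different surfaces, which the skew-symmetric potential $A$ allows us to avoid. Oriented varifolds serve a similar purpose for binormal flow in \cite{JerrardSmets} and for mean curvature flow in \cite{HenselLaux}. Identifying the curvature of the reduced boundary through the locality of varifold mean curvature is an idea of Sch\"atzle \cite{Schaetzle} and R\"oger \cite{Roeger}. Carrying the energy as a separate variable and concatenating solutions are devices from the theory of the Euler equations, see \cite{BFH}.

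\section{The Relative Entropy and its Gronwall Estimate}

In this section and the next, $I(t)$ is as in Theorem~\ref{ThmUniqueness}, and all constants depend only on $d$, $T$, and $(I(t))_{t\in[0,T]}$.

\subsection{Extending the normal and the velocity of the smooth solution}

Let $s(\cdot,t)$ be the signed distance to $I(t)$, positive in $\Omega_I(t)$, and let $\varrho:=\min\{|s|,1\}$. Fix $r\in(0,1)$ such that $s$ is smooth on $\{|s|<2r\}$. Choose an even cutoff $\eta\in C_c^\infty((-r,r))$ with $\eta(0)=1$ and $0\leq\eta(\sigma)\leq1-c\min\{\sigma^2,1\}$ for some $c>0$. We define
\begin{gather*}
\xi:=\eta(s)\nabla s,\qquad h:=-\Div\xi,\qquad K:=\Pi_{\nabla s}\nabla h,\\
A:=K\otimes\nabla s-\nabla s\otimes K,\qquad B:=\Div A .
\end{gather*}
These fields are smooth and compactly supported, and $\Div B=0$. We write $D_t:=\partial_t+B\cdot\nabla$ and
\begin{align*}
Z:=D_t\xi+(\nabla B)^T\xi,\qquad\text{where }\big((\nabla B)^T\xi\big)_k=\xi\cdot\partial_kB .
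\end{align*}

\begin{lemma}\label{LemExtension}
On $I(t)$ we have $A\xi=\Pi_\xi\nabla h=\nabla_IH$ and $D_ts=0$. Furthermore,
\begin{align}\label{Transport}
|\xi\cdot D_t\xi|\leq C\varrho^2,\qquad|Z-(Z\cdot\xi)\xi|\leq C\varrho .
\end{align}
\end{lemma}

\begin{proof}
On $I(t)$ we have $h=-\Delta s=H$, and hence $A\xi=K=\nabla_IH$. The skew-symmetry of $A$ gives
\begin{align*}
B\cdot\nabla s=\Div(A^T\nabla s)-A:\nabla^2s=-\Div K .
\end{align*}
As $K\cdot\nabla s=0$ and $(\nabla s\cdot\nabla)\nabla s=0$, the divergence of $K$ equals its tangential divergence, which is $\Delta_IH$ on $I(t)$. Since $\partial_ts=v=\Delta_IH$ there, we get $D_ts=0$ on $I(t)$. The estimates now follow from
\begin{align*}
\xi\cdot D_t\xi=\eta(s)\eta'(s)D_ts,\qquad Z=\eta'(s)(D_ts)\nabla s+\eta(s)\nabla(D_ts),
\end{align*}
because $\eta'(0)=0$ and $\nabla(D_ts)$ is normal on $I(t)$.
\end{proof}

\subsection{The relative entropy inequality}

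For a weak solution we define
\begin{align}\label{DefE}
E(t):=e(t)+\int\chi\Div\xi\dx=e(t)-\int\chi h\dx .
\end{align}
Since $|\xi|\leq1$ and $P(\Omega(t))\leq e(t)$, we have $E(t)\geq0$ for every $t$. At $t=0$ it equals the tilt excess $\int_{\partial^*\Omega_0}(1-\xi\cdot n)\dH$.

\begin{theorem}\label{ThmGronwall}
Every weak solution satisfies, for all $T'\in[0,T]$,
\begin{align*}
E(T')+\frac12\int_0^{T'}\!\!\int|G-An|^2\dV\dt\leq E(0)+C\int_0^{T'}E(t)\dt .
\end{align*}
\end{theorem}

\subsection{Coercivity of the relative entropy}

\begin{lemma}\label{LemCoercive}
For a.\,e.\ $t$ we have $\int(1-\xi\cdot n)\dV\leq E(t)$. For all $x\in\Rd$ and $n\in\Sd$,
\begin{subequations}
\begin{align}
\label{CoerA}
\varrho^2+|n-\xi|^2+|\xi\cdot(n-\xi)|&\leq C(1-\xi\cdot n),\\
\label{CoerB}
|An-\Pi_n\nabla h|^2&\leq C(1-\xi\cdot n).
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{Compat}. For \eqref{CoerA} we use $c\varrho^2\leq1-|\xi|\leq1-\xi\cdot n$, the inequality $|n-\xi|^2\leq2(1-\xi\cdot n)$, and the identity $\xi\cdot(n-\xi)=(1-|\xi|^2)-(1-\xi\cdot n)$. The function $An-\Pi_n\nabla h$ is bounded and Lipschitz in $(x,n)$ for $|n|\leq1$. By Lemma~\ref{LemExtension} it vanishes if $x\in I(t)$ and $n=\xi(x,t)$. It is therefore bounded by $C(\varrho+|n-\xi|)$, which gives \eqref{CoerB}.
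\end{proof}

\subsection{Time evolution of the relative entropy}

For smooth $\varphi$, we apply \eqref{Compat} to the fields $A^T\nabla\varphi$ and $\varphi B$. Both have the divergence $B\cdot\nabla\varphi$, so that
\begin{align}\label{Parts}
\int\nabla\varphi\cdot An\dV=-\int\chi\,B\cdot\nabla\varphi\dx=\int\varphi\,B\cdot n\dV .
\end{align}

\begin{lemma}\label{LemEvolution}
With $w:=n-\xi$, we have for all $T'\in[0,T]$
\begin{align}\label{Evolution}
\begin{split}
E(T')-E(0)\leq&-\int_0^{T'}\!\!\int(G-\Pi_n\nabla h)\cdot(G-An)\dV\dt\\
&-\int_0^{T'}\!\!\int w\cdot(w\cdot\nabla)B+w\cdot Z+\xi\cdot D_t\xi\dV\dt .
\end{split}
\end{align}
\end{lemma}

\begin{proof}
We use \eqref{Dissipation}, test \eqref{Continuity} with $h$, and add \eqref{Curvature}. Since $-\int\chi\,\partial_th\dx=-\int\partial_t\xi\cdot n\dV$, this yields
\begin{align*}
E(T')-E(0)\leq\int_0^{T'}\!\!\int-|G|^2+G\cdot\nabla h+G\cdot An+\Pi_n:\nabla B-\partial_t\xi\cdot n\dV\dt .
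\end{align*}
Both $G$ and $An$ are orthogonal to $n$, whence
\begin{align*}
-|G|^2+G\cdot\nabla h+G\cdot An=-(G-\Pi_n\nabla h)\cdot(G-An)+\nabla h\cdot An .
\end{align*}
The field $\Div(B\otimes\xi-\xi\otimes B)=(\xi\cdot\nabla)B+(\Div\xi)B-(B\cdot\nabla)\xi$ is divergence-free. Thus \eqref{Parts} and \eqref{Compat} give
\begin{align*}
\int\nabla h\cdot An\dV=-\int(\Div\xi)B\cdot n\dV=\int\big((\xi\cdot\nabla)B-(B\cdot\nabla)\xi\big)\cdot n\dV .
\end{align*}
Finally, $\Pi_n:\nabla B=-n\cdot(n\cdot\nabla)B$. The terms without $G$ therefore add up to $-n\cdot(w\cdot\nabla)B-n\cdot D_t\xi$. Inserting $n=w+\xi$ gives \eqref{Evolution}.
\end{proof}

\subsection{Proof of the Gronwall inequality}

\begin{proof}[Proof of Theorem~\ref{ThmGronwall}]
By Young's inequality and \eqref{CoerB},
\begin{align*}
-(G-\Pi_n\nabla h)\cdot(G-An)\leq-\frac12|G-An|^2+C(1-\xi\cdot n).
\end{align*}
By \eqref{Transport}, the integrand in the second line of \eqref{Evolution} is bounded in absolute value by $C(|w|^2+\varrho|w|+|\xi\cdot w|+\varrho^2)$. Lemma~\ref{LemCoercive} concludes the proof.
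\end{proof}

\section{Estimate for the Volume Error}

\begin{proof}[Proof of Theorem~\ref{ThmUniqueness}]
\emph{Step 1: Stability.} Let $\vartheta$ be the composition of $s$ with a smooth odd nondecreasing function which is the identity near zero and is locally constant outside $(-r,r)$. Then $|\vartheta|$ is comparable to $\varrho$, so $\int(\chi_I-\chi)\vartheta\dx$ is comparable to $E_{\mathrm{vol}}$. Lemma~\ref{LemExtension} and the argument for \eqref{CoerB} give
\begin{align}\label{Weight}
|D_t\vartheta|\leq C\varrho,\qquad|\Pi_n\nabla\vartheta|^2\leq C(1-\xi\cdot n).
\end{align}
We test \eqref{Continuity} with $\vartheta$, write $G=(G-An)+An$, and use \eqref{Parts} to find
\begin{align*}
\frac{d}{dt}\int\chi\vartheta\dx=\int\chi\,D_t\vartheta\dx-\int(G-An)\cdot\Pi_n\nabla\vartheta\dV .
\end{align*}
As $\vartheta=0$ on $I(t)$ and $\Div B=0$, we also have $\frac{d}{dt}\int\chi_I\vartheta\dx=\int\chi_ID_t\vartheta\dx$. Hence, by \eqref{Weight},
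\begin{align*}
\frac{d}{dt}\int(\chi_I-\chi)\vartheta\dx\leq CE_{\mathrm{vol}}+CE+\frac14\int|G-An|^2\dV .
\end{align*}
We integrate in time and add the inequality of Theorem~\ref{ThmGronwall}. Gronwall's lemma then yields \eqref{Stability}.

\emph{Step 2: Uniqueness.} If $\Omega_0=\Omega_I(0)$, then $E(0)=E_{\mathrm{vol}}(0)=0$, so $E$ and $E_{\mathrm{vol}}$ vanish on $[0,T]$. Thus $\chi=\chi_I$ and $e(t)=P(\Omega_I(t))$. By Lemma~\ref{LemCoercive}, $V_t$ is concentrated on $\{x\in I(t),\,n=\xi(x,t)\}$, and \eqref{Compat} shows that it has multiplicity one. Theorem~\ref{ThmGronwall} gives $G=A\xi=\nabla_IH$.
\end{proof}

\section{Construction of Weak Solutions}

We approximate \eqref{SD} by an explicit time discretization of the gradient flow of a Moreau--Yosida type envelope of the perimeter. Its advantage is that the mean curvature of each approximate surface is the restriction of a smooth function, so that \eqref{Motivation} holds exactly.

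\subsection{The approximation scheme}

Let $\eps\in(0,\frac12)$ and let $\rho_\eps$ be a standard radial mollifier. For $u\in L^2(\Rd)$ we define
\begin{align}\label{Envelope}
\mathcal P_\eps(u):=\min\Big\{P(F)+\frac1{2\eps}\|\rho_\eps*\chi_F-u\|_{L^2}^2\,:\,|F|<\infty\Big\}.
\end{align}
A minimizing sequence has bounded perimeter and hence bounded volume. The minimum is therefore attained, by compactness in $L^1_{\mathrm{loc}}$ and Fatou's lemma.

\begin{lemma}\label{LemStep}
Let $F$ be a minimizer in \eqref{Envelope}, let $\Gamma:=\partial^*F$, and set
\begin{gather*}
H:=\frac1\eps\,\rho_\eps*(u-\rho_\eps*\chi_F)\in C^\infty(\Rd),\qquad G:=\Pi_n\nabla H,\\
D:=\int_\Gamma|G|^2\dH,\qquad f:=\rho_\eps*\Div(G\,\Hm\llcorner\Gamma).
\end{gather*}
Then for all $X\in C^1_c(\Rd;\Rd)$ and all $\tau>0$ we have
\begin{gather}
\label{FirstVariation}
\int_\Gamma\Pi_n:\nabla X+H\,n\cdot X\dH=0,\\
\label{Descent}
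\mathcal P_\eps(u+\tau f)\leq\mathcal P_\eps(u)-\tau\Big(1-\frac{\tau}{2\eps}\|\nabla\rho_\eps\|_{L^2}^2P(F)\Big)D .
\end{gather}
If $d=2$, then $\Gamma$ is a finite union of disjoint smooth Jordan curves.
\end{lemma}

\begin{proof}
The function $H$ and its derivatives are bounded. Expanding the square, we obtain for any competitor $F'$
\begin{align}\label{Comparison}
P(F)\leq P(F')-\int H(\chi_{F'}-\chi_F)\dx+\frac1{2\eps}\|\rho_\eps*(\chi_{F'}-\chi_F)\|_{L^2}^2 .
\end{align}
If $F'$ is the image of $F$ under the flow of $X$ at time $\sigma$, the last term is at most $C_\eps|F\triangle F'|^2=O(\sigma^2)$. Differentiating at $\sigma=0$ gives \eqref{FirstVariation}.

Using $F$ as a competitor for $u+\tau f$, we get
\begin{align*}
\mathcal P_\eps(u+\tau f)\leq\mathcal P_\eps(u)+\frac\tau\eps\int(u-\rho_\eps*\chi_F)f\dx+\frac{\tau^2}{2\eps}\|f\|_{L^2}^2 .
\end{align*}
The middle term equals $-\tau\int_\Gamma\nabla H\cdot G\dH=-\tau D$. Since $\|f\|_{L^2}^2\leq\|\nabla\rho_\eps\|^2_{L^2}P(F)D$, this proves \eqref{Descent}.

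Finally, \eqref{Comparison} implies $P(F)\leq P(F')+\Lambda|F\triangle F'|$ with $\Lambda:=\|H\|_{L^\infty}+\frac1{2\eps}$. In the plane, the reduced boundary of such a set is a closed subset and an embedded $C^1$ manifold \cite[Part III]{Maggi}. By \eqref{FirstVariation} it is smooth with curvature $H$. As its length is finite, its components are closed curves, and each of them has length at least $2\pi/\|H\|_{L^\infty}$.
\end{proof}

We write $P_0:=P(\Omega_0)$ and choose $\tau:=\eps^2/(1+P_0\|\nabla\rho_\eps\|_{L^2}^2)$. Starting from $u_0:=\rho_\eps*\chi_{\Omega_0}$, we pick a minimizer $F_k$ for $u_k$ and set $u_{k+1}:=u_k+\tau f_k$, with $f_k$ as in Lemma~\ref{LemStep}. We have $\mathcal P_\eps(u_0)\leq P_0$, and \eqref{Descent} gives by induction
\begin{align}\label{DiscreteEnergy}
\mathcal P_\eps(u_{k+1})+(1-\eps)\tau D_k\leq\mathcal P_\eps(u_k)\leq P_0 .
\end{align}
We denote by $u^\eps$, $F^\eps$, $G^\eps$, $D^\eps$, and $e^\eps$ the functions of time which equal $u_k$, $F_k$, $G_k$, $D_k$, and $\mathcal P_\eps(u_k)$ on $[k\tau,(k+1)\tau)$. We let $V^\eps_t$ be the image of $\Hm\llcorner\partial^*F^\eps(t)$ under $x\mapsto(x,n(x))$.

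\subsection{Passage to the limit}

\begin{proposition}\label{PropLimit}
Every sequence $\eps\to0$ has a subsequence along which the following holds for some weak solution with initial datum $\Omega_0$. We have $F^\eps(t)\to\Omega(t)$ in $L^1_{\mathrm{loc}}$ and $e^\eps(t)\to e(t)$ for every $t>0$. The measures $V^\eps_t\dt$ and $G^\eps V_t^\eps\dt$ converge weakly-$*$ to $V_t\dt$ and $GV_t\dt$. Moreover,
\begin{align}\label{DBound}
\limsup_{\eps\to0}\int_{t_1}^{t_2}D^\eps\dt\leq e(t_1)-e(t_3)\qquad\text{for }0\leq t_1<t_2<t_3 .
\end{align}
\end{proposition}

\begin{proof}
By Helly's theorem we may assume that $e^\eps$ converges pointwise to some $e\leq P_0$, and we redefine $e(0):=P_0$. Then \eqref{DBound} follows from \eqref{DiscreteEnergy}.

The mass of $V_t^\eps$ is at most $e^\eps(t)$. Hence a subsequence of $V^\eps_t\dt$ converges to a measure of the form $V_t\dt$, where $V_t$ has mass at most $e(t)$. The fields $G^\eps$ are bounded in $L^2(V^\eps_t\dt)$, so a subsequence of $G^\eps V_t^\eps\dt$ converges to $GV_t\dt$ for some $G$. The $L^2$ norm on open time intervals is lower semicontinuous under this convergence \cite[Theorem 2.34]{AFP}. Together with \eqref{DBound}, this gives \eqref{Dissipation}. The constraint $G\cdot n=0$ is linear and passes to the limit.

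Let $\varphi\in C_c^\infty(\Rd)$. On any time interval $J$ we have $\int_J\int|G^\eps|\,\mathrm dV^\eps_t\dt\leq2P_0|J|^{1/2}$. By construction,
\begin{align*}
\int\big(u^\eps(t_2)-u^\eps(t_1)\big)\varphi\dx=-\int_{t_1}^{t_2}\!\!\int G^\eps\cdot\nabla(\rho_\eps*\varphi)\,\mathrm dV^\eps_t\dt+O(\tau^{1/2}).
\end{align*}
Furthermore, $\|u^\eps-\rho_\eps*\chi_{F^\eps}\|_{L^2}^2\leq2\eps P_0$ and $\|\rho_\eps*\chi_{F^\eps}-\chi_{F^\eps}\|_{L^1}\leq\eps P_0$. Thus the functions $t\mapsto\int\chi_{F^\eps(t)}\varphi\dx$ are equicontinuous up to a vanishing error. For each $t$, the sets $F^\eps(t)$ have bounded volume and perimeter. A diagonal argument now gives $F^\eps(t)\to\Omega(t)$ in $L^1_{\mathrm{loc}}$ for every $t\geq0$, with $\Omega(0)=\Omega_0$, and \eqref{Continuity} follows.

The approximations satisfy the identity in \eqref{Compat}. They also satisfy \eqref{Curvature}, by \eqref{FirstVariation} with $X=\Div A$ and \eqref{Parts} with $\varphi=H$. Both identities are linear in $(\chi,V,GV)$. We multiply them by test functions in time, pass to the limit, and use a countable dense set of fields $X$ and $A$ to recover them for a.\,e.\ $t$.
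\end{proof}

Together with Theorem~\ref{ThmUniqueness}, this shows that for smooth initial data the scheme converges to the classical solution as long as the latter exists and stays embedded.

\section{Identification of the Curvature and of the Flux}

\subsection{A compactness result at fixed time}

\begin{proposition}\label{PropStatic}
Let $F_j$ be sets of finite perimeter with $F_j\to F$ in $L^1_{\mathrm{loc}}$ and $\limsup_jP(F_j)\leq p<\infty$. Assume that $\Gamma_j:=\partial^*F_j$ satisfies \eqref{FirstVariation} with some $H_j\in C^1(\Rd)$. Set $G_j:=\Pi_n\nabla H_j$ and assume $\int_{\Gamma_j}|G_j|^2\dH\to D<\infty$.

Then $\Gamma:=\partial^*F$ is $C^2$-rectifiable, its mean curvature $H$ is approximately differentiable a.\,e., and $\int_\Gamma|\nabla_\Gamma H|^2\dH\leq D$. For all $X\in C_c(\Rd;\Rd)$ with $|X|\leq1$,
\begin{align}\label{StaticFlux}
\limsup_{j\to\infty}\Big|\int_{\Gamma_j}G_j\cdot X\dH-\int_\Gamma\nabla_\Gamma H\cdot X\dH\Big|\leq3\sqrt{(p-P(F))D}.
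\end{align}
If $d=2$ and each $\Gamma_j$ is a finite union of disjoint smooth Jordan curves, then the left-hand side of \eqref{StaticFlux} is zero.
\end{proposition}

We rely on three results from geometric measure theory.
\begin{itemize}
\item Allard's theorem \cite[Theorem 6.4]{Allard}: A limit of integral varifolds with uniformly bounded masses and first variations is an integral varifold with bounded first variation.
\item The closure theorem \cite[Theorem 27.3]{Simon}: A weak limit of integer rectifiable currents without boundary and with uniformly bounded masses is integer rectifiable.
\item Menne's theorem \cite{Menne}: If $W$ is an integral varifold whose first variation $\delta W$ is a Radon measure, then countably many $C^2$ submanifolds cover $\|W\|$-almost all points. On each of them, the density of the absolutely continuous part of $-\delta W$ with respect to $\|W\|$ agrees $\|W\|$-a.\,e.\ with the mean curvature vector of the submanifold.
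\end{itemize}

\begin{proof}[Proof of Proposition~\ref{PropStatic}]
It suffices to argue along a subsequence of an arbitrary subsequence. Let $M$ be an upper bound for $P(F_j)$ and $\int_{\Gamma_j}|G_j|^2\dH$.

\emph{Step 1: Lifting the curvature.} Let $\mu_j$ be the image of $\Hm\llcorner\Gamma_j$ under $x\mapsto(x,n(x),H_j(x))$. We regard it as a measure on $\Rd\times\Sd\times[-\infty,\infty]$ and call the last variable $\lambda$. We may assume that $\mu_j\to\mu$ and $G_j\mu_j\to G\mu$ weakly-$*$. Here $\mu$ has mass at most $p$, $G\cdot n=0$, and $\int|G|^2\dmu\leq D$. Testing \eqref{FirstVariation} with $g(H_j)X$ gives
\begin{align}\label{Renormalized}
\int g(\lambda)\big(\Pi_n:\nabla X+\lambda\,n\cdot X\big)+g'(\lambda)\,G_j\cdot X\dmu_j=0
\end{align}
for all $g\in C^1(\R)$. If $g$ has compact support, the same identity holds for $(\mu,G)$.

Let $\Lambda\geq1$. Let $\zeta$ be smooth, equal to $0$ on $[-\Lambda,\Lambda]$ and to $1$ outside $[-2\Lambda,2\Lambda]$, with $0\leq\zeta\leq1$ and $|\zeta'|\leq2/\Lambda$. The choice $g=\zeta/\lambda$ shows that $|\int\zeta\,n\cdot X\dmu_j|\leq CM\|X\|_{C^1}/\Lambda$. We let $j\to\infty$ and then $\Lambda\to\infty$. The part of $\mu$ with infinite curvature thus does not contribute to $\nabla\chi_F$, that is,
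\begin{align}\label{FirstMoment}
\int_{\{|\lambda|<\infty\}}n\cdot X\dmu=\int_\Gamma n\cdot X\dH .
\end{align}

\emph{Step 2: Integrality.} By the coarea formula, the image of $|G_j|\Hm\llcorner\Gamma_j$ under $H_j$ has a density $\ell_j$ with $\int_\R\ell_j\leq M$. For a.\,e.\ pair $a<b$ the following holds: $a$ and $b$ are Lebesgue points of every $\ell_j$, the set $\{\lambda=a\}\cup\{\lambda=b\}$ is $\mu$-null, and, by Fatou's lemma, $\liminf_j(\ell_j(a)+\ell_j(b))<\infty$.

Let $g$ tend to the indicator function of $J:=(a,b)$ in \eqref{Renormalized}. We see that the integral varifold $\Gamma_j\cap\{H_j\in J\}$ has first variation at most $M\max\{|a|,|b|\}+\ell_j(a)+\ell_j(b)$. By Allard's theorem, the unoriented varifold $W_J$ induced by $\mu\llcorner\{\lambda\in J\}$ is integral and has bounded first variation.

We use this for a countable dense family of pairs $(a,b)$. Exhausting $\R$, we find a countably rectifiable set $\Sigma$ with a measurable unit normal $\nu$ such that
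\begin{align*}
\mu\llcorner\{|\lambda|<\infty\}=\gamma_x(\mathrm dn,\mathrm d\lambda)\,(\Hm\llcorner\Sigma)(\mathrm dx).
\end{align*}
For a.\,e.\ $x$, the finite measure $\gamma_x$ is concentrated on $\{n=\pm\nu(x)\}$, and it gives integer mass to $\{\lambda\in J\}$ for every $J$ in the family. Its $\lambda$-marginal is therefore a finite sum $\sum_{\lambda\in L(x)}\theta_\lambda(x)\delta_\lambda$ with positive integers $\theta_\lambda(x)$.

We set $\theta:=\sum_{\lambda}\theta_\lambda$ and $\Sigma_\lambda:=\{x\in\Sigma:\lambda\in L(x)\}$. Since $\sum_\lambda\Hm(\Sigma_\lambda)\leq p$, all but countably many of the sets $\Sigma_\lambda$ are $\Hm$-null. We write $\bar\mu$ for the $(x,\lambda)$-marginal of $\mu$ on $\Rd\times\R$ and $\langle\cdot\rangle$ for the conditional mean given $(x,\lambda)$.

\emph{Step 3: The mean curvature.} We disintegrate $\langle G\rangle\bar\mu=\beta_\lambda(\mathrm dx)\,\omega(\mathrm d\lambda)$, where $\omega$ is a nonnegative measure and $\beta_\lambda$ is a vector measure of total variation one concentrated on $\Sigma_\lambda$. By \eqref{Renormalized} for $\mu$, the distributional derivative of $\beta_\lambda(X)\,\omega(\mathrm d\lambda)$ is a Radon measure on $\R$. Hence $\beta_\lambda(X)\,\omega(\mathrm d\lambda)$ is absolutely continuous for every $X\in C^1_c$. Using countably many $X$ and $\beta_\lambda\neq0$, we deduce that $\omega$ is absolutely continuous. We absorb its density into $\beta_\lambda$.

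Letting $g$ tend to the indicator function of $J=(a,b)$, we obtain for a.\,e.\ $a<b$
\begin{align*}
\delta W_J(X)=-\int_{\{\lambda\in J\}}\lambda\,n\cdot X\dmu+\beta_b(X)-\beta_a(X).
\end{align*}
The last two measures are concentrated on $\Hm$-null sets, so they form the singular part of $\delta W_J$. By Menne's theorem, $\Sigma$ is $C^2$-rectifiable. Its mean curvature vector $\mathbf H(x)$ is the $\gamma_x$-average of $\lambda n$ over $\{\lambda\in J\}$ whenever this set has positive mass. We apply this to a countable dense family of intervals $J$, which can isolate each point of $L(x)$. With $c:=\langle n\cdot\nu\rangle$, we get
\begin{align}\label{Locality}
\mathbf H(x)\cdot\nu(x)=c(x,\lambda)\,\lambda\qquad\text{for a.\,e.\ }x\in\Sigma\text{ and all }\lambda\in L(x).
\end{align}

\emph{Step 4: The gradient of the mean curvature.} The graph of $H_j$ over the oriented boundary $\Gamma_j$ is an integer rectifiable current in $\Rd\times\R$. It has no boundary, and its mass is at most $2M$. It is given by the $(x,\lambda)$-marginal of $\Theta(n,G_j)\mu_j$, where
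\begin{align*}
\Theta(n,G):={*n}+e_{d+1}\wedge\iota_G({*n}).
\end{align*}
Here $*n$ is the unit $(d-1)$-vector orienting $n^\perp$ and $\iota_G$ is the contraction with $G$. As $\Theta$ is affine in $G$, these currents converge to $\langle\Theta(n,G)\rangle\bar\mu$, which is integer rectifiable by the closure theorem. Since $n=\pm\nu$, we have on the set $\{c\neq0\}$
\begin{align*}
\langle\Theta(n,G)\rangle=c\;\Theta\big(\nu,c^{-1}\langle(n\cdot\nu)G\rangle\big).
\end{align*}
The tangent planes of the limit current are thus not vertical there. Consequently, $\bar\mu$-almost all of $\{c\neq0\}$ is covered by the graphs of countably many $C^1$ functions $\lambda_i$ over $C^1$ hypersurfaces. Comparing tangent planes and multiplicities gives a.\,e.\ on these graphs
\begin{align}\label{Graph}
c\,\nabla_\Sigma\lambda_i=\langle(n\cdot\nu)G\rangle,\qquad c\,\theta_\lambda\in\mathbb Z .
\end{align}

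By \eqref{FirstMoment}, almost all of $\Gamma$ lies in $\Sigma$, and on $\Gamma$ the vector $\int n\,\mathrm d\gamma_x$ is the inner unit normal of $F$. We may take $\nu$ to be this normal there. In particular, for a.\,e.\ $x\in\Gamma$ there is some $\lambda\in L(x)$ with $c(x,\lambda)\neq0$. By \eqref{Locality} and \eqref{Graph}, $\Gamma$ splits into countably many measurable pieces on each of which $H=c\lambda_i$ with a fixed rational number $c$ and a fixed $i$. Thus $H$ is approximately differentiable a.\,e., with $\nabla_\Gamma H=\langle(n\cdot\nu)G\rangle$. As $\theta_\lambda\geq1$, we get $|\nabla_\Gamma H|^2\leq\int|G|^2\,\mathrm d\gamma_x$, and hence $\int_\Gamma|\nabla_\Gamma H|^2\dH\leq D$.

\emph{Step 5: The flux.} On $U:=\Gamma\cap\{\theta=1\}$, the measure $\gamma_x$ is the Dirac mass at $(\nu,H)$, and $G=\nabla_\Gamma H$. As $\theta\geq2$ on $\Gamma\setminus U$, we have $\Hm(\Gamma\setminus U)\leq p-P(F)$. The complement of $\{x\in U,\,|\lambda|<\infty\}$ therefore has $\mu$-measure at most $2(p-P(F))$. By the Cauchy--Schwarz inequality,
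\begin{align*}
\Big|\int G\cdot X\dmu-\int_\Gamma\nabla_\Gamma H\cdot X\dH\Big|\leq(\sqrt2+1)\sqrt{(p-P(F))D},
\end{align*}
which proves \eqref{StaticFlux}.

\emph{Step 6: The planar case.} By density we may assume $X\in C^1_c$. Consider a component $\gamma$ of $\Gamma_j$ with length $\ell$, unit tangent $\mathbf t$, and curvature $\kappa=H_j$. Denoting derivatives with respect to arc length by primes, we have $\mathbf t'=\kappa n$ and $G_j=\kappa'\mathbf t$. Set $D_\gamma:=\int_\gamma|\kappa'|^2$. The mean value of $\kappa$ is $\bar\kappa=\pm2\pi/\ell$, and $|\kappa-\bar\kappa|^2\leq\ell D_\gamma$. Since $\int_\gamma n=\int_\gamma\kappa n=0$, we have
\begin{align*}
\int_\gamma\kappa'\mathbf t=-\int_\gamma\kappa^2n=-\int_\gamma(\kappa-\bar\kappa)^2n .
\end{align*}
Comparing $X$ with its value at one point of $\gamma$, we infer
\begin{align*}
\Big|\int_\gamma X\cdot n\Big|+\Big|\int_\gamma X\cdot\kappa'\mathbf t\Big|\leq\|X\|_{C^1}\big(\ell^2+\ell^2D_\gamma+\ell^{3/2}D_\gamma^{1/2}\big).
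\end{align*}
Hence the components of length at most $\ell_0\leq1$ contribute at most $3M\|X\|_{C^1}\ell_0$ to $\int_{\Gamma_j}X\cdot n$ and to $\int_{\Gamma_j}X\cdot G_j$, uniformly in $j$.

There are at most $M/\ell_0$ longer components. Up to translations, their constant-speed parametrizations are bounded in $H^3$. Along a subsequence, each of them either leaves every compact set or converges weakly in $H^3$ and strongly in $C^2$. Letting $\ell_0\to0$, a diagonal argument gives countably many closed immersed $H^3$ curves $\gamma_i$ with $\sum_i\int_{\gamma_i}(1+|\kappa_i'|^2)\leq2M$ and
\begin{align}\label{Curves}
\int_\Gamma X\cdot n=\sum_i\int_{\gamma_i}X\cdot n_i,\qquad\lim_{j\to\infty}\int_{\Gamma_j}X\cdot G_j=\sum_i\int_{\gamma_i}X\cdot\kappa_i'\mathbf t_i .
\end{align}

Almost every point of $\bigcup_i\gamma_i$ is passed finitely many times. Transversal intersections are countable, and two $H^3$ graphs have the same derivatives up to order three a.\,e.\ on the set where they agree. Reversing the normal changes the sign of each of $n_i$, $\kappa_i$, and $\kappa_i'\mathbf t_i$. At a.\,e.\ point, the triples $(n_i,\kappa_i,\kappa_i'\mathbf t_i)$ of the different passages therefore agree up to a common sign. By the first identity in \eqref{Curves}, these signs cancel off $\Gamma$. On $\Gamma$ they leave exactly one passage, with the normal $n$ of $F$, and for this passage $\kappa_i=H$ and $\kappa_i'\mathbf t_i=\nabla_\Gamma H$. The second sum in \eqref{Curves} thus equals $\int_\Gamma X\cdot\nabla_\Gamma H$.
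\end{proof}

\subsection{Proof of the existence theorem}

\begin{proof}[Proof of Theorem~\ref{ThmExistence}]
\emph{Step 1: Curvature and flux.} Consider a weak solution given by Proposition~\ref{PropLimit}. By \eqref{DBound} and Fatou's lemma, $\liminf_\eps D^\eps(t)\leq|e'(t)|$ for a.\,e.\ $t$. Proposition~\ref{PropStatic} with $p=e(t)$ then yields (ii). The functions $H=-\Div_\Gamma n$ and $\nabla_\Gamma H$ arise from the measurable family $\nabla\chi(\cdot,t)$ by approximate limits, so they are jointly measurable in $(x,t)$.

We define $R_t$ as the $x$-marginal of $GV_t$ minus $\nabla_\Gamma H\,\Hm\llcorner\Gamma(t)$. Then \eqref{BVform} is a restatement of \eqref{Continuity}. Let $X\in C_c(\Rd\times(t_1,t_2);\Rd)$ with $|X|\leq1$, and set
\begin{align*}
r^\eps(t):=\int G^\eps\cdot X\,\mathrm dV_t^\eps-\int_{\Gamma(t)}\nabla_\Gamma H\cdot X\dH .
\end{align*}
For every $\alpha>0$ and a.\,e.\ $t$ we have
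\begin{align}\label{Pointwise}
\limsup_{\eps\to0}\Big(r^\eps(t)-\frac3{2\alpha}D^\eps(t)\Big)\leq\frac{3\alpha}2\big(e(t)-P(\Omega(t))\big).
\end{align}
Indeed, along subsequences on which $D^\eps(t)$ converges, this follows from \eqref{StaticFlux} and Young's inequality. If $D^\eps(t)\to\infty$, the expression in parentheses tends to $-\infty$.

This expression is bounded from above by $\alpha P_0+(P_0|e'(t)|)^{1/2}$, which is locally integrable. Hence Fatou's lemma and \eqref{DBound} give, after taking the supremum over $X$,
\begin{align*}
\int_{t_1}^{t_2}|R_t|(\Rd)\dt\leq\frac{3\alpha}2\int_{t_1}^{t_2}\big(e(t)-P(\Omega(t))\big)\dt+\frac3{2\alpha}\big(e(t_1)-e(t_2+)\big).
\end{align*}
We differentiate with respect to the interval for each rational $\alpha$ and then optimize in $\alpha$. This proves \eqref{Residual}. If $d=2$, Lemma~\ref{LemStep} and the last statement of Proposition~\ref{PropStatic} show that \eqref{Pointwise} holds with zero on the right-hand side. Letting $\alpha\to\infty$ gives $R_t=0$.

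\emph{Step 2: Reduction of the energy defect.} Let
\begin{align*}
t_*:=\inf\{t\geq0:e(t)-P(\Omega(t))>\delta\}.
\end{align*}
If $t_*=\infty$, we are done. Otherwise, the monotonicity of $e$ and the lower semicontinuity of $t\mapsto P(\Omega(t))$ imply $P(\Omega(t_*))\leq e(t_*)-\delta$. In particular, $t_*>0$. On $[t_*,\infty)$ we replace the solution by one from Proposition~\ref{PropLimit} with initial datum $\Omega(t_*)$ and initial energy $P(\Omega(t_*))$. This only lowers $e(t_*)$, so the concatenation is a weak solution. It satisfies (ii) and (iii) by Step~1, and it satisfies (i) on $[0,t_*]$.

We repeat this procedure with the new piece. Each restart lowers the initial energy by at least $\delta$, so the procedure ends after at most $P_0/\delta$ restarts.
\end{proof}

\end{document}
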